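# Uniqueness of bounded solutions of the Landau equation, with or without walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a weak solution of the inhomogeneous Landau equation that is bounded by $C\langle v\rangle^{-22}$ and stays away from vacuum is determined by its initial datum. The datum may be large and discontinuous. The result holds for all potentials, including Coulomb, in the whole space and in any bounded $C^{1,1}$ domain with Maxwell or in-flow boundary conditions. At this rate of decay, it settles the uniqueness question left open by Carrapatoso and Mischler. We also obtain large-data local well-posedness for the Landau and Vlasov–Poisson–Landau equations in non-convex domains.

## 1. Introduction

### 1.1. The problem

Fix $\gamma\in[-3,1]$. Let $\Omega$ be a bounded $C^{1,1}$ domain in $\mathbb R^3$, or $\mathbb R^3$ itself. We assume no decay in $x$, so the torus is included. On $\mathcal U=(0,T)\times\Omega\times\mathbb R^3$ consider

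$$YF+Z\cdot\nabla_vF=\mathcal Q(F,F),\qquad Y=\partial_t+v\cdot\nabla_x,\quad Z=E(t,x)+v\times B(t,x).\tag{1}$$

Here $\mathcal Q(F^*,F)=\nabla_v\cdot(A[F^*]\nabla_vF-b[F^*]F)$, and

$$A[F]=a*_vF,\quad a(z)=|z|^\gamma(|z|^2I-z\otimes z),\quad b[F]=\nabla_v\cdot A[F],\quad c[F]=\nabla_v\cdot b[F].$$

The Landau equation is the case $Z=0$, and $\gamma=-3$ is the Coulomb potential.

Let $n$ be the outer normal and $v_n=v\cdot n$. Put $\Gamma=(0,T)\times\partial\Omega\times\mathbb R^3$ and $\Gamma_\pm=\Gamma\cap\{\pm v_n>0\}$. On $\Gamma_-$ we impose

$$F=\mathcal RF+h,\qquad \mathcal RF=\alpha F(t,x,v-2v_nn)+\beta M\widetilde F,\qquad \widetilde F=\int_{w_n>0}Fw_n\,dw,\tag{2}$$

where $M=(2\pi\vartheta^2)^{-1}e^{-|v|^2/2\vartheta}$. The functions $\alpha(x),\beta(x)\ge0$, $\vartheta(x)>0$ and $h(t,x,v)$ are Lipschitz, and $\alpha+\beta\le1$. *Maxwell reflection* means $\alpha+\beta=1$ and $h=0$.

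A **solution** is a distributional solution of (1) such that:

- $\langle v\rangle^{22}|F|+|E|+|B|\le K$ for some $K$;
- $\nabla_vF$ is square integrable on bounded subsets of $\mathcal U$;
- (2) holds in the trace sense.

A solution is **nondegenerate** if, after enlarging $K$,

$$A[F]\ge K^{-1}\sigma,\qquad \sigma(v)=\langle v\rangle^\gamma(\langle v\rangle^2I-v\otimes v).\tag{3}$$

This holds whenever $F\ge0$ and $\inf_{t,x}\int F\,dv>0$; see §2.

### 1.2. Previous results

**With walls.** For specular reflection, well-posedness near equilibrium was proved by Guo, Hwang, Jang and Ouyang [GHJO] using a mirror extension. Dong, Guo and Ouyang [DGO] added the Poisson field. Dong, Guo and Yastrzhembskiy [DGY] treated the relativistic Vlasov–Maxwell–Landau system.

For general Maxwell reflection, Carrapatoso and Mischler [CM] constructed global solutions from small weighted $L^\infty$ perturbations of a Maxwellian. They explicitly left uniqueness open.

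Ouyang and Wu [OW] recently proved well-posedness for in-flow and purely diffuse walls in $C^3$ domains. Their data are small Gaussian perturbations of class $C^5$ that satisfy two compatibility conditions. See also [KS] for boundary-driven nonequilibrium and [S, Z, KW] for linear boundary regularity.

**Without walls.** Henderson, Snelson and Tarfulea [HST] constructed solutions from large bounded data when $\gamma<0$, and proved uniqueness for Hölder data. Henderson and Wang [HW] weakened the required modulus in $v$ to a logarithmic one. The best large-data result is due to Wang [W], who proves uniqueness of *uniformly continuous* solutions that decay like $\langle v\rangle^{-44}$, for $\gamma<0$.

For hard potentials, uniqueness with irregular data is left open in [ST]. Small perturbations on the torus are treated in [KGH], and bounded spatially homogeneous solutions in [F].

### 1.3. New results

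Write $\|f\|_m=\|\langle x\rangle^{-2}\langle v\rangle^mf\|_{L^2(\Omega\times\mathbb R^3)}$.

**Theorem 1.** *Two nondegenerate solutions of (1)–(2) with the same initial datum and the same fields coincide.*

*More precisely, let $F_1,F_2$ be nondegenerate solutions with fields $(E_i,B_i)$, and let $f=F_1-F_2$. For $0<s<\tau\le\min(T,\tau_*)$,*

$$\sup_{t\le\tau}\|f(t)\|_8^2\le C\Big(\omega(s)+s^{-2}\|f(0)\|_{10}^2+\int_0^\tau\|\langle x\rangle^{-2}(E_1-E_2,B_1-B_2)\|_{L^2(\Omega)}^2dt\Big).\tag{4}$$

*The constants $C,\tau_*>0$ depend only on $\gamma,\Omega,K$ and the boundary data. The function $\omega$ depends only on $F_2$, and $\omega(0+)=0$.*

In particular, solutions with a common $K$ depend continuously on their data. No smallness, continuity, compatibility or convexity is assumed.

**Corollary 2.**

*(a) For small data, the global solutions of [CM, Theorem 1.1] are unique among nondegenerate solutions. This covers every accommodation coefficient and every exponential weight allowed there, and the weights $\langle v\rangle^k$ with $k\ge22$.*

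*(b) The solutions of [HST] with $\langle v\rangle^{22}F_0\in L^\infty$, under the uniform positivity assumption on $F_0$ made there, are unique among nondegenerate solutions.*

*(c) Let $\Omega$ be bounded. Nondegenerate solutions of each of the following systems are determined by their initial data:*

- *Vlasov–Poisson–Landau: $B=0$, $E=-\nabla\phi$, $-\Delta\phi=\int F\,dv-\bar\rho$, $\phi|_{\partial\Omega}=0$, with $\bar\rho\in L^\infty(\Omega)$ given.*
- *Vlasov–Maxwell–Landau: $(E,B)$ is a bounded $L^2$ mild solution of $\partial_tE-\nabla\times B=-\int vF\,dv$, $\partial_tB+\nabla\times E=0$, $E\times n=0$.*

**Theorem 3.** *Let $\Omega$ be bounded, with Maxwell reflection. Let $F_0$ be measurable, with*

$$\delta\mathbf 1_{|v|\le\delta}\le F_0\le K\langle v\rangle^{-22}$$

*for some $\delta,K>0$. Then there is $T>0$ such that the Landau equation has exactly one nonnegative solution on $[0,T]$ with datum $F_0$. The same holds for the Vlasov–Poisson–Landau system.*

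We do not cover the weights $8+\gamma<k<22$ of [CM]. Theorem 1 assumes (3) for both solutions, whereas [W] assumes it for only one. For the Maxwell system we prove uniqueness only.

### 1.4. Method

The equation for $f$ contains the source $\nabla_v\cdot(A[f]\nabla_vF_2)$, so we must bound $\int|A[f]|^2|\nabla_vF_2|^2$. If $d$ is the distance to the wall, scaling gives only $|\nabla_vF_2|^2\lesssim1/\min(t,d)$. This bound is not integrable at $t=0$ or at the wall.

We use the idea with which [DGY] close their top-order estimate. The dangerous factor is a *velocity average*. One can therefore extend across the wall, accept the resulting jump, and recover the missing regularity from an averaging lemma. Boundary terms are controlled by a trace estimate with weight $v_n^2$.

We apply this idea to $A[f]$, with extension by zero in place of the mirror extension. Section 4 shows that $A[f]$ gains a power of $t$ over $f$ and does not concentrate at the wall. Section 3 improves the scaling bound for $\nabla_vF_2$ by a power of $d/t$, without using any regularity at grazing velocities. Together these gains close the estimate.

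## 2. Preliminaries

It suffices to treat $T\le1$. We write $\nabla=\nabla_v$ and

$$|\xi|_\sigma^2=\sigma\xi\cdot\xi=\langle v\rangle^\gamma(|\xi|^2+|v\times\xi|^2).$$

**Geometry.** Let $d$ be the signed distance to $\partial\Omega$, positive inside. It is $C^{1,1}$ on $\{|d|<2d_0\}$ for some $d_0\le1$. Extend $n$ as $-\nabla_xd$ times a cutoff that takes values in $[0,1]$, is supported in this set, and equals $1$ on $\{|d|\le d_0\}$. Extend $\alpha,\beta,\vartheta$ to Lipschitz functions with the same bounds. If $\Omega=\mathbb R^3$, put $d=\infty$ and $n=0$.

**Traces.** We use the standard trace theorem ([M], [CM, Theorem 2.8], [Z, §2.1]). Suppose that $u$ is bounded, $Yu=\nabla\cdot U_1+U_0$, and $\nabla u,U_0,U_1$ are $L^2$ on bounded sets. Then $u\in C([0,T];L^2_{\rm loc})$ and $u$ has a trace on $\Gamma$. For $\Xi\in C^{1,1}(\mathbb R)$ and Lipschitz $\varphi$ with bounded support, on every time interval,

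$$\Big[\int\Xi(u)\varphi\,dx\,dv\Big]+\int_\Gamma\Xi(u)\varphi v_n=\int\Big(\Xi(u)Y\varphi+U_0\Xi'(u)\varphi-U_1\cdot\nabla(\Xi'(u)\varphi)\Big).\tag{5}$$

Choosing $\Xi$ to vanish on the local range of $u$ shows that the trace inherits pointwise bounds. It also shows that the trace agrees with any continuous extension of $u$.

**Coefficients.** If $|F|\le\langle v\rangle^{-10}$, then

$$|A[F]\xi\cdot\xi|\le C|\xi|_\sigma^2,\qquad |\nabla A[F]|\le C\langle v\rangle^{\gamma+1},\qquad |c[F]|\le C\langle v\rangle^\gamma.\tag{6}$$

Indeed, $a(z)\xi\cdot\xi=|z|^\gamma|z\times\xi|^2$. The region $|v-w|<1$ contributes $O(\langle v\rangle^{-10})$. Elsewhere use $|v-w|^p\le C\langle v\rangle^p\langle w\rangle^{|p|}$.

With $\rho=\int F\,dv$, we also have

$$\frac{\operatorname{tr}A}{\langle v\rangle^2}=2\rho\langle v\rangle^\gamma+O(1),\quad \frac{b\cdot v}{\langle v\rangle^2}=-2\rho\langle v\rangle^\gamma+O(1),\quad c=-2(\gamma+3)\rho\langle v\rangle^\gamma+O(1).\tag{7}$$

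For $\gamma\le0$ this follows from (6). For $\gamma>0$, expand the kernels $2|z|^{\gamma+2}$, $-2|z|^\gamma z$ and $-2(\gamma+3)|z|^\gamma$.

If $0\le F\le K\langle v\rangle^{-22}$ and $\rho\ge\rho_0>0$, then (3) holds. To see this, fix a ball $B_R$ that carries mass at least $\rho_0/2$. The points $w\in B_R$ with $|(v-w)\times\xi|\le\epsilon(|\xi|+|v\times\xi|)$ lie in a tube of radius $C_R\epsilon$. For small $\epsilon$ they carry mass at most $\rho_0/4$. At the other points of $B_R$ we have $|v-w|\simeq\langle v\rangle$, and (3) follows.

**Energy identity.** Suppose $Yw+Z\cdot\nabla w=\mathcal Q(F^*,w)+\nabla\cdot H$, and let $A,b,c$ be the coefficients of $F^*$. For a weight $\varphi(x,v)$, formula (5) and integration by parts give

$$\frac12\Big[\int w^2\varphi\Big]+\frac12\int_\Gamma w^2\varphi v_n+\int\varphi A\nabla w\cdot\nabla w=\int w^2\mathcal M\varphi-\int H\cdot\nabla(w\varphi),\tag{8}$$

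$$\mathcal M\varphi=\tfrac12\big(v\cdot\nabla_x\varphi+Z\cdot\nabla\varphi+A:\nabla^2\varphi-c\varphi\big)+b\cdot\nabla\varphi.$$

Weights with unbounded support are justified by cutoffs.

For a nondegenerate solution, take $w=F^*=F$ and $\varphi=\langle x\rangle^{-4}\langle v\rangle^{33}$. Since $|\mathcal M\varphi|\le C\langle v\rangle\varphi$, we obtain

$$\int_0^T\!\!\int_\Omega\langle x\rangle^{-4}D\,dx\,dt<\infty,\qquad D(t,x):=\int\langle v\rangle^{30}|\nabla F|^2dv.\tag{9}$$

**De Giorgi estimates.** Let

$$Q_r(z_0)=\{t_0-r^2<t\le t_0,\ |x-x_0-(t-t_0)v_0|<r^3,\ |v-v_0|<r\},\qquad Q_r=Q_r(0).$$

Consider in $Q_1$ the equation

$$Yu=\nabla\cdot(\mathsf A\nabla u)+\mathsf b\cdot\nabla u+\mathsf s,\tag{10}$$

with bounded measurable coefficients and $\mathsf A$ symmetric and uniformly elliptic. By [GIMV] and [GM, Theorem 7, Propositions 9 and 12], weak solutions $u$ and nonnegative weak subsolutions $w$ satisfy

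$$\begin{aligned}\|u\|_{C^\nu(Q_{1/2})}+\|\nabla u\|_{L^2(Q_{1/2})}&\le C(\|u\|_\infty+\|\mathsf s\|_\infty),\\ \|w\|_{L^\infty(Q_{1/2})}&\le C(\|w\|_{L^2(Q_1)}+\|\mathsf s\|_\infty).\end{aligned}\tag{11}$$

Here $C$ and $\nu\in(0,1)$ depend only on the bounds for $\mathsf A$ and $\mathsf b$.

## 3. A gradient bound for one solution

**Proposition 4.** *There is $\kappa_1\in(0,1)$ such that every nondegenerate solution satisfies, almost everywhere,*

$$D(t,x)\le C\big(t^{-1}+t^{-\kappa_1}d(x)^{\kappa_1-1}\big).$$

We need an interior estimate that allows coefficients that are rough in time, as in [DY, HW]. We prove it by Caffarelli's perturbation method.

**Lemma 5.** *There is $\epsilon_0>0$, depending only on the ellipticity constants, with the following property. Suppose that $u$ is a bounded solution of (10), and that*

$$|\mathsf A(t,x,v)-\mathsf A_0(t)|+|\mathsf b|+|\nabla\cdot\mathsf A|\le\epsilon_0$$

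*for some measurable $\mathsf A_0$. Then $\operatorname{osc}_{Q_r}u\le Cr(\operatorname{osc}_{Q_1}u+\|\mathsf s\|_\infty)$ for $r\le1$.*

*Proof.* First let $Yu=\mathsf A_0(t):\nabla^2u$ and $|u|\le1$ in $Q_{1/2}$. The vector fields $\partial_{x_i}$ and $\partial_{v_i}+t\partial_{x_i}$ commute with this equation. Apply (11) repeatedly to difference quotients along them, as in [CC, §5.3]. This bounds $\nabla_xu$, $\nabla u$ and $\nabla^2u$, and hence $\partial_tu$, by a constant $C_1$ in $Q_{1/4}$. We can therefore fix $\theta\le1/4$ such that

$$|u-u(0)-\nabla u(0)\cdot v|\le\tfrac12\theta^{3/2}\quad\text{in }Q_\theta.$$

Next, there is $\epsilon_1>0$ with the following property. If $u$ solves (10), $|u|\le1$, and $|\mathsf A-\mathsf A_0|,|\mathsf b|,|\mathsf s|\le\epsilon_1$, then $|u-q-p\cdot v|\le\theta^{3/2}$ in $Q_\theta$ for some $q$ and some $|p|\le C_1$.

Otherwise, take counterexamples with $\epsilon_1\to0$. By (11), a subsequence converges uniformly in $Q_{1/2}$, with gradients bounded in $L^2$. We may assume that the matrices $\mathsf A_0$ converge weak-$*$. Since they do not depend on $v$, we can move both velocity derivatives onto the test function and pass to the limit. This contradicts the first paragraph.

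Now normalize so that $|u|\le1$ and $|\mathsf s|\le\epsilon_1/2$. Starting from $q_0=0$ and $p_0=0$, apply the preceding property inductively to

$$u_j=\theta^{-3j/2}(u-q_j-p_j\cdot v)(\theta^{2j}t,\theta^{3j}x,\theta^jv).$$

This gives $|p_{j+1}-p_j|\le C_1\theta^{j/2}$, so $|p_j|\le2C_1$. The source for $u_j$ is $\theta^{j/2}(\mathsf s+(\mathsf b+\nabla\cdot\mathsf A)\cdot p_j)$. It is bounded by $\epsilon_1$ when $\epsilon_0$ is small, so the induction continues. Hence $\operatorname{osc}_{Q_{\theta^j}}u\le C\theta^j$. ∎

*Proof of Proposition 4.*

**Step 1: rescaling.** We use the change of variables of [CSS]. Given $z_0$ and $r\le1$, put $V=\langle v_0\rangle$, $S=\sigma(v_0)^{1/2}$, $\varrho=rV^{-5/2}$ and

$$\Lambda(t,x,v)=(t_0+\varrho^2t,\ x_0+\varrho^2tv_0+\varrho^3Sx,\ v_0+\varrho Sv).$$

Since $|S^{\pm1}|\le V^{3/2}$,

$$Q_{\theta rV^{-4}}(z_0)\subset\Lambda Q_\theta\subset Q_{\theta r/V}(z_0).\tag{12}$$

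Suppose $Q_r(z_0)\subset\mathcal U$. Then $F\circ\Lambda$ solves (10) with

$$\mathsf A=S^{-1}AS^{-1},\qquad \mathsf b=-\varrho S^{-1}(b+Z),\qquad \mathsf s=-\varrho^2cF.$$

By (3) and (6), $\mathsf A$ is elliptic uniformly in $z_0$. Since $|S^{-1}|=V^{-\gamma/2}$, we have $|\mathsf b|+|\nabla\cdot\mathsf A|\le Cr$ and $|\mathsf s|\le Cr^2V^{-22}$. Thus (11) and (12) give

$$\operatorname{osc}_{Q_s(z_0)}F\le CV^{-18}(s/r)^\nu\qquad(s\le r).\tag{13}$$

**Step 2: the interior gradient.** Define

$$r(z)=\tfrac12\big(\min(t,d(x))/\langle v\rangle\big)^{1/2},\qquad o(z)=\operatorname{osc}_{Q_{r(z)}(z)}F+r(z)^2\langle v\rangle^{-22}.$$

Then $Q_{r(z)}(z)\subset\mathcal U$ and $o(z)\le C\langle v\rangle^{-22}$.

Use $\Lambda$ with $r=\epsilon r(z_0)$. For $(t,x,v)\in\Lambda Q_1$, let $\bar x=x_0+(t-t_0)v_0$. For every velocity $w$,

$$|F(t,x,w)-F(t,\bar x,w)|\le C\langle w\rangle^{-18}\big(\epsilon\langle w\rangle^{1/2}\big)^\nu\le C\epsilon^\nu\langle w\rangle^{-10}.$$

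This follows from (13) at $(t,\bar x,w)$ if $|x-\bar x|^{1/3}<r(t,\bar x,w)$, and from the bound on $F$ otherwise.

We also have $|S^{-1}|^2|\nabla A||v-v_0|\le C\epsilon$. So (6) yields $|\mathsf A(t,x,v)-\mathsf A(t,0,0)|\le C\epsilon^\nu$ in $Q_1$.

Fix $\epsilon$ so that Lemma 5 applies. It shows that $F$ is locally Lipschitz in $v$, with $|\nabla F(z)|\le C\langle v\rangle^4o(z)/r(z)$. Consequently

$$D(t,x)\le\frac{C}{\min(t,d)}\int\langle v\rangle^{39}o^2\,dv\le\frac{C}{\min(t,d)}\int\langle v\rangle^{-4}o^{1/22}\,dv.\tag{14}$$

This proves the proposition unless $\varepsilon=d(x_0)/t_0$ is small.

In that case put $\eta=\varepsilon^{\theta_0}$. We choose $\theta_0>0$ so small that each of the finitely many quantities $\eta^{-C}\varepsilon^{c}$ below is at most $\eta^2$. We claim that

$$o(z_0)\le C\eta\qquad\text{if }|v_0\cdot n(x_0)|\ge\eta\text{ and }|v_0|\le1/\eta.\tag{15}$$

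The other velocities have measure $O(\eta)$ with respect to $\langle v\rangle^{-4}dv$. So (14) and (15) prove the proposition with $\kappa_1=\theta_0/22$.

**Step 3: outgoing velocities.** Let $\mathcal O_\eta=\{z\in\mathcal U:v_n\ge\eta,\ |v|\le1/\eta\}$ and $z_s=(t-s,x-sv,v)$. If $z\in\mathcal O_\eta$ and $0\le s\le c\eta^3$, then $v\cdot n(x-sv)\ge\eta/2$, so $d(x-sv)\ge d(x)+s\eta/2$. Therefore

$$Q_R(z_s)\subset\mathcal U\quad\text{if}\quad s+R^2\le c\eta^3t\ \text{ and }\ R^3\le d(x)+s\eta/2.\tag{16}$$

Take $s=0$ and $R=c\eta^2\min(t_0^{1/2},d(x_0)^{1/3})$. Then $r(z_0)/R\le C\eta^{-2}\varepsilon^{1/6}$, and (13) proves (15) for outgoing velocities.

We also need a modulus of continuity up to the wall. For $z,z'\in\mathcal O_\eta$ with $t'\le t$, we claim that

$$|F(z)-F(z')|\le C(\eta^{-3}\Delta^{1/12})^\nu,\qquad \Delta=\frac{|t-t'|+|x-x'|}{t^{3/2}}+\frac{|v-v'|}{t^{1/2}}.\tag{17}$$

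We may assume $0<\Delta\le c\eta^{36}$. For $s\le c\eta^3t^{3/2}$, condition (16) allows the radius $R(s)=c\eta^2s^{1/3}$. Since $z_{2s}\in Q_{2\sqrt s}(z_s)$, summing (13) over dyadic values of $s$ gives

$$|F(z)-F(z_s)|\le C(\eta^{-2}s^{1/6})^\nu.$$

The same holds for $z'$.

Choose $s=t^{3/2}\Delta^{1/2}$. Then $z'_s\in Q_{r'}(z_s)$ with $r'=2(\Delta/\eta)^{1/3}t^{1/2}$, and $r'/R(s)\le C\eta^{-3}\Delta^{1/6}$. One more use of (13) proves (17).

Thus $F$ extends continuously to $\Gamma_+$, and (17) holds for its trace.

**Step 4: incoming velocities.** Suppose $v_0\cdot n(x_0)\le-\eta$, and let $R=\varepsilon^{1/4}t_0^{1/2}$. Throughout $Q_R(z_0)$ we have $v_n\le-\eta/2$. In particular, $d(x_0-sv_0)$ decreases at rate at least $\eta/2$ for $0\le s\le R^2$. This has two consequences.

First, points of $Q_R(z_0)\cap\mathcal U$ satisfy $t_0-t\le2(\varepsilon t_0+R^3)/\eta$. So the cylinder crosses the wall, and

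$$|Q_R(z_0)\cap\mathcal U|\le4\varepsilon^{1/4}\eta^{-1}|Q_R|.\tag{18}$$

Second, any two points of $Q_R(z_0)\cap\Gamma$ satisfy $|t-t'|+|x-x'|\le C\eta^{-2}R^3$. Their specular reflections lie in the closure of $\mathcal O_{\eta/2}$ and have $\Delta\le C\eta^{-3}\varepsilon^{1/4}$. Hence (17) controls the oscillation of the specular term in (2).

Estimate (17) also controls the part of $\widetilde F$ with $w_n\ge2\eta$ and $|w|\le1/\eta$. The rest of $\widetilde F$ is $O(\eta)$. Since the boundary data are Lipschitz,

$$\operatorname{osc}_{Q_R(z_0)\cap\Gamma}F\le C\eta+C\eta^{-C}\varepsilon^{\nu/48}\le C\eta.$$

Let $l$ be the supremum of this trace. Following [S], extend $w=(F-l)_+$ by zero outside $\Omega$. The boundary term in (5) vanishes for every convex $\Xi$ that is zero on $(-\infty,l]$. So $w$ is a weak subsolution in all of $Q_R(z_0)$, if we use the matrix $\sigma$ and no lower-order terms outside $\Omega$.

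Rescale with $r=R$. By (11), (12) and (18),

$$w\le C\eta^{-C}\varepsilon^{1/8}+CR^2\le C\eta\quad\text{in }Q_{RV^{-4}/2}(z_0).$$

This cylinder contains $Q_{r(z_0)}(z_0)$, because $r(z_0)\le\varepsilon^{1/4}R$. The same argument applies to $-F$. This proves (15). ∎

## 4. Velocity averages of a difference

This section uses only the transport operator and the boundary condition. Let $|g|\le C\langle x\rangle^{-2}\langle v\rangle^{-22}$, and suppose

$$Yg=\nabla\cdot G_1+G_0,\qquad g=\mathcal Rg\ \text{ on }\Gamma_-.$$

For $\tau\le T$ define

$$X=X(\tau)=\sup_{t\le\tau}\|\langle v\rangle^8g(t)\|_{L^2}^2+\int_0^\tau\|\langle v\rangle^6(\nabla g,G_0,G_1)\|_{L^2}^2dt,$$

$$\mathfrak a(t,x)=\sup_v\langle v\rangle^{-3}|A[g](t,x,v)|.$$

**Proposition 6.** *Suppose $X<\infty$. There is $\kappa_2\in(0,1)$ such that, for all $\delta,\epsilon\in(0,1)$,*

$$\int_0^\tau\!\!\int_{0<d<\delta}\mathfrak a^2\le C_\epsilon\delta^{1-\epsilon}X,\tag{19}$$

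$$\int_0^\tau\!\!\int_\Omega\mathfrak a^2\le C\tau^{1+\kappa_2}X+C\|g(0)\|_{L^2}^2.\tag{20}$$

Below, all time integrals are over $(0,\tau)$. Put $u=\langle v\rangle^5g$. Then $Yu=\nabla\cdot U_1+U_0$, and

$$\sup_t\|\langle v\rangle^2u\|_{L^2}^2+\int\langle v\rangle^2|(\nabla u,U_0,U_1)|^2\le CX.$$

By (5), for $\varphi=\varphi(x,v)$,

$$\int_\Gamma u^2\varphi v_n-\int u^2v\cdot\nabla_x\varphi=-\Big[\int u^2\varphi\Big]+2\int\big(U_0u\varphi-U_1\cdot\nabla(u\varphi)\big).\tag{21}$$

The choice $\varphi=v_n$ gives the weighted trace estimate used in [S, DGY]:

$$\int_\Gamma u^2v_n^2\le CX.\tag{22}$$

### 4.1. The wall layer: proof of (19)

We first prove a Hardy inequality at the grazing set, in the spirit of Niebel and Valentini [NV]. For $\lambda\le\lambda_*:=d_0^{1/3}$, put

$$m(\lambda)=\lambda^{-2}\int_{d<\lambda^3,\ |v_n|<3\lambda}u^2.$$

Let $\delta\le\lambda^3/2$. In (21) take $\varphi=p(v_n/\lambda)\phi(d)$, where:

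- $p$ is odd and Lipschitz, nonnegative on $(0,\infty)$, equal to $1$ on $[1,2]$, and supported in $[-3,3]$;
- $\phi$ is the tent function on $[0,\lambda^3]$ with peak $\phi(\delta)=1$.

Since $v\cdot\nabla_xd=-v_n$ and $|v\cdot\nabla_xv_n|\le C|v|^2$,

$$\int u^2v_np(v_n/\lambda)\phi'(d)\le CX+\frac C\lambda\int_{\operatorname{supp}\varphi}|u|\big(|U_1|+|v|^2|u|\big)\le C(X+m(\lambda)).$$

Now $\phi'=1/\delta$ on $(0,\delta)$, and $\phi'\ge-2\lambda^{-3}$ elsewhere. Hence

$$\frac\lambda\delta\int_{d<\delta,\ \lambda\le|v_n|\le2\lambda}u^2\le C(X+m(\lambda)).\tag{23}$$

For $P\ge2$, the fundamental theorem of calculus in the variable $v_n$ gives

$$\int_{|v_n|<3\lambda}u^2dv\le\frac CP\int_{P\lambda\le v_n\le2P\lambda}u^2dv+CP\lambda^2\int|\nabla u|^2dv.$$

Integrate this over $\{d<\lambda^3\}$, and use (23) with $(P\lambda,\lambda^3)$ in place of $(\lambda,\delta)$. If $P\lambda\le\lambda_*$, we obtain

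$$m(\lambda)\le CP^{-2}m(P\lambda)+CPX.$$

Fix $P$ with $CP^{-2}\le1/2$. Since $m\le CX$ on $[\lambda_*/P,\lambda_*]$, iteration gives $m(\lambda)\le CX$ for every $\lambda\le\lambda_*$.

Now let $\delta\le d_0/2$ and $\lambda_1=(2\delta)^{1/3}$. We treat three ranges of $v_n$.

- For $|v_n|<\lambda_1$, use $m(\lambda_1)\le CX$.
- For $\lambda_1\le|v_n|\le\lambda_*$, sum (23) over dyadic $\lambda$.
- For $|v_n|\ge\lambda_*$, use (21) with $\varphi=\tanh(v_n)\phi(d)$, where $\phi$ is the tent on $[0,d_0]$ with peak at $\delta$. This gives $\int_{d<\delta}u^2v_n\tanh v_n\le C\delta X$.

Together these yield

$$\int_{d<\delta}|v_n|^{1-\epsilon}u^2\le C_\epsilon\delta^{1-\epsilon/3}X.$$

Finally, Cauchy–Schwarz gives $\mathfrak a^2\le C_\epsilon\int|w_n|^{1-\epsilon}u^2dw$, because

$$\int|v-w|^{2\gamma+4}|w_n|^{\epsilon-1}\langle w\rangle^{-10}dw\le C_\epsilon\langle v\rangle^6.$$

To check this near $w=v$, use $|v-w|^{-2}\le|v_n-w_n|^{-\epsilon/2}|v'-w'|^{\epsilon/2-2}$, where primes denote tangential components.

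This proves (19) for $\delta\le d_0/2$. For larger $\delta$, use $\mathfrak a\le C\|u\|_{L^2_v}$. ∎

### 4.2. The initial layer: proof of (20)

We may assume that $\tau$ is small. Put $L=\tau^{-1/400}$. Let $1\le R\le L$, and let $\chi\in C_c^1(B_R)$ satisfy $\|\chi\|_{C^1}\le1$. Extend $g,G_0,G_1$ by zero outside $(0,\tau)\times\Omega$, and set $g_\chi=\int g\chi\,dv$. We first prove

$$\|g_\chi\|_{L^2(\mathbb R^4)}^2\le CR^3L^{-1/20}\big(\tau X+\|g(0)\|_{L^2}^2\big).\tag{24}$$

Let $J$ be a standard mollifier in $(t,x)$ at scale $\tau/L$.

**Step 1: high frequencies.** On the whole space, $Yg=\nabla\cdot G_1+\Sigma$, where

$$\Sigma=G_0+g(0)\delta_{t=0}-g(\tau)\delta_{t=\tau}-v_ng\,\delta_{(0,\tau)\times\partial\Omega}.$$

By (22) and the Sobolev trace theorem, $\|\Sigma\|^2_{L^2_vH^{-s}_{t,x}}\le C_sX$ for $s>1/2$.

We now run the averaging argument of [DL]. Let $\xi=(\xi_0,\xi')$ be dual to $(t,x)$. For small $\lambda$, the set

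$$\{v\in B_R:|\xi_0+v\cdot\xi'|\le2\lambda|\xi|\}$$

has measure at most $CR^3\lambda$. Indeed, if it is nonempty, then $|\xi'|\ge|\xi|/(4R)$.

Split $\chi$ with a smooth cutoff in $(\xi_0+v\cdot\xi')/(\lambda|\xi|)$. On the set above, use Cauchy–Schwarz. For the other piece, divide the equation by $\xi_0+v\cdot\xi'$ and integrate by parts in $v$. This gives

$$|\widehat{g_\chi}(\xi)|^2\le CR^3\Big(\lambda\|\hat g\|_{L^2_v}^2+\lambda^{-4}|\xi|^{-2}\|(\hat G_1,\hat\Sigma)\|_{L^2_v}^2\Big).$$

Take $\lambda=L^{-1/20}$, $N=L^{1/2}/\tau$ and $2s=1+1/1602$, so that $N^{2s-2}=\tau L^{-1/4}$. The integral over $|\xi|>N$ is then at most $CR^3L^{-1/20}\tau X$. For $|\xi|\le N$ we have $|1-\hat J(\xi)|\le CL^{-1/2}$. Hence

$$\|g_\chi-J*g_\chi\|_{L^2}^2\le CR^3L^{-1/20}\tau X.\tag{25}$$

**Step 2: low frequencies.** For a test function $\Phi$ that vanishes at $t=\tau$, formula (5) reads

$$\int_\Gamma g\Phi v_n=\int gY\Phi+I(\Phi),\qquad I(\Phi)=\int g(0)\Phi(0)+\int(G_0\Phi-G_1\cdot\nabla\Phi).\tag{26}$$

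Fix $(t_0,x_0)$ with $|t_0|<2\tau$. For $0\le t\le\tau$, define

$$\Phi_1(t,x,v)=\chi(v)\int_t^\tau J\big(t_0-t',\,x_0-x-(t'-t)v\big)\,dt',$$

and put $\Phi_1=0$ for $t\ge\tau$. This function is supported in $|x-x_0|\le2L\tau$, and

$$|\Phi_1|+|\nabla\Phi_1|+\tau|\nabla_{t,x}\Phi_1|\le CL^6\tau^{-3}.\tag{27}$$

Also $Y\Phi_1=-\chi(v)J(t_0-t,x_0-x)$. So (26) and the boundary condition give

$$(J*g_\chi)(t_0,x_0)=I(\Phi_1)-\int_{\Gamma_+}g\Theta v_n,$$

$$\Theta=\Phi_1-\alpha\Phi_1(t,x,v-2v_nn)-\beta\int_{w_n<0}\Phi_1M|w_n|\,dw.$$

The boundary term is absent unless $|d(x_0)|\le2L\tau$. In that case $|n|=1$ on $B_{2L\tau}(x_0)$. The function $\Theta$ is then supported in this ball in $x$, vanishes for $t\ge\tau$, and satisfies (27).

We now transport $\Theta$ back into $\Omega$. Let $\eta=L^{-19}$. Choose a product $\zeta$ of cutoffs in $v_n/\eta$ and $\eta|v|$, supported in $\{v_n\ge\eta,\ |v|\le2/\eta\}$ and equal to $1$ on $\{v_n\ge2\eta,\ |v|\le1/\eta\}$. For $x\in\overline\Omega$, set

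$$\Phi_2=\zeta\,\Theta(t+\mathsf t,\,x+\mathsf tv,\,v),\qquad \mathsf t=d(x)/v_n.$$

Then $\Phi_2=\zeta\Theta$ on $\Gamma$. On the support of $\Phi_2$ we have $\mathsf t\le\tau$, and hence $d<d_0$ and $|x-x_0|\le4\tau/\eta$. There,

$$|1+Y\mathsf t|=\mathsf t\,|v\cdot\nabla_xv_n|/v_n\le C\tau\eta^{-3},\qquad |\nabla\mathsf t|\le\tau/\eta,\qquad |Y\zeta|\le C\eta^{-3}.$$

Since $Y[\Theta(t+\mathsf t,x+\mathsf tv,v)]=(1+Y\mathsf t)\,Y\Theta$, we obtain

$$|\Phi_2|+|\nabla\Phi_2|+|Y\Phi_2|\le CL^6\tau^{-3}\eta^{-4}.$$

Applying (26) to $\Phi_2$ now gives

$$|(J*g_\chi)(t_0,x_0)|\le CL^6\tau^{-3}\Big(\eta^{-4}\int_{B_{4\tau/\eta}(x_0)}h_1\,dx+\int_{\partial\Omega\cap B_{2L\tau}(x_0)}h_2\,dS\Big),$$

where

$$h_1=\int_{|v|\le2/\eta}\Big(|g(0)|+\int_0^\tau|(g,G_0,G_1)|\,dt\Big)dv,\qquad h_2=\int_0^\tau\!\!\int_{v_n>0}(1-\zeta)|g|v_n\,dv\,dt.$$

By Cauchy–Schwarz and (22),

$$\|h_1\|_{L^2}\le C\eta^{-3/2}\big(\|g(0)\|_{L^2}+\sqrt{\tau X}\big),\qquad \|h_2\|_{L^2(\partial\Omega)}\le C\sqrt{\eta\tau X}.$$

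Integration over $B_r(x_0)$ is an operator of norm at most $Cr^3$ on $L^2(\mathbb R^3)$. By Schur's test, integration over $\partial\Omega\cap B_r(x_0)$ has norm at most $Cr^{5/2}$ from $L^2(\partial\Omega)$ to $L^2(\mathbb R^3)$. Therefore

$$\|J*g_\chi\|_{L^2}\le C\big(\tau^{1/2}L^6\eta^{-17/2}+L^{17/2}\eta^{1/2}\big)\big(\|g(0)\|_{L^2}+\sqrt{\tau X}\big).$$

The first bracket is at most $2L^{-1}$. Together with (25), this proves (24).

**Step 3: the Landau kernel.** For $|y|\le1$, the bounds $|a(z)|\le C|z|^{\gamma+2}$ and $|\nabla a(z)|\le C|z|^{\gamma+1}$ give

$$\|\langle w\rangle^{-5}(a(v-w-y)-a(v-w))\|_{L^2_w}\le C|y|^{1/2}\langle v\rangle^3,$$

$$\|\langle w\rangle^{-5}a(v-w)\|_{L^2(|w|>R)}\le CR^{-1/2}\langle v\rangle^3.$$

Let $g_R$ be the mollification of $g$ in velocity at scale $1/R$. The two bounds imply

$$\mathfrak a^2\le CR^{-1}\|u\|_{L^2_v}^2+CR^{10}\int_{|w|<R}|g_R(w)|^2dw.$$

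For $|w|<R$, the value $g_R(w)$ is the average of $g$ against a function supported in $B_{2R}$ with $C^1$ norm at most $CR^4$. So (24) gives

$$\int\mathfrak a^2\le C\big(R^{-1}+R^{24}L^{-1/20}\big)\big(\tau X+\|g(0)\|_{L^2}^2\big).$$

The choice $R=L^{1/500}$ proves (20). ∎

## 5. Uniqueness and stability

As in [CM], we adapt the weight to the wall. Put $\psi=(v_n)_+^3e^{-|v|^2}$, so that $0\le\psi\le1/2$, and set

$$W=W_0+K_0\psi,\qquad W_0=\langle v\rangle^{20}(\langle v\rangle^2+|x|^2)^{-2}.$$

Then $\langle x\rangle^{-4}\langle v\rangle^{16}\le W\le C\langle x\rangle^{-4}\langle v\rangle^{20}$ and $|\nabla W|\le CW$.

**Lemma 7.** *For $K_0$ large, the following hold.*

*(i) If $|F^*|\le K\langle v\rangle^{-22}$ and $A[F^*]\ge0$, then $\mathcal MW\le CW$ in (8).*

*(ii) If $|w|\le C\langle v\rangle^{-22}$, and $|w|\le\mathcal R|w|$ on $\Gamma_-$, then $\int w^2Wv_n\,dv\ge0$ on the wall.*

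*Proof.* (i) The terms involving $\psi$, $Z$ and $v\cdot\nabla_x$ are $O(W)$. For some $q(x,v)\in[16,20]$,

$$\nabla W_0=q\langle v\rangle^{-2}W_0\,v,\qquad \nabla^2W_0=q\langle v\rangle^{-2}W_0I+O(\langle v\rangle^{-4}W_0)\,v\otimes v.$$

By (6) and (7), the remaining terms equal $\big((\gamma+3-q)\rho\langle v\rangle^\gamma+O(1)\big)W_0$. This is $O(W_0)$ when $\gamma\le0$. When $\gamma>0$, the inequality $\operatorname{tr}A\ge0$ and (7) force $\rho\ge0$, so the leading term is nonpositive.

(ii) Let $C_M=\sup_x\int_{v_n<0}M^2W_0|v_n|\,dv$. On $\Gamma_-$ we have $W=W_0$, which is radial in $v$. By convexity,

$$\int_{v_n<0}w^2W|v_n|\le\alpha\int_{v_n>0}w^2Wv_n+\beta C_M\Big(\int_{v_n>0}|w|v_n\Big)^2.$$

By dominated convergence, we can choose $K_0$ so that $\int_{v_n>0}v_n/W\,dv\le1/C_M$ on the whole wall. Cauchy–Schwarz and $\alpha+\beta\le1$ finish the proof. ∎

*Proof of Theorem 1.* The difference $f=F_1-F_2$ satisfies $f=\mathcal Rf$ on $\Gamma_-$, and

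$$Yf+Z_1\cdot\nabla f=\mathcal Q(F_1,f)+\nabla\cdot H,\qquad H=A[f]\nabla F_2-b[f]F_2-(Z_1-Z_2)F_2.$$

Note that $|\xi|+|A[F_1]\xi|\le C\langle v\rangle^{3/2}|\xi|_\sigma$. Apply (8) with $\varphi=W$. Lemma 7, condition (3) and Gronwall's inequality give

$$\sup_{t\le\tau}\|f\|_8^2+\int\langle x\rangle^{-4}\langle v\rangle^{16}|\nabla f|_\sigma^2\le C\|f(0)\|_{10}^2+C\int_0^\tau\|H\|_{12}^2dt.\tag{28}$$

The function $g=\langle x\rangle^{-2}f$ fits the setting of §4, with

$$G_1=\langle x\rangle^{-2}\big(A[F_1]\nabla f-(b[F_1]+Z_1)f+H\big),\qquad G_0=f\,v\cdot\nabla_x\langle x\rangle^{-2}.$$

The quantity $X(\tau)$ is finite by (9). It is bounded by a constant times the right side of (28).

Splitting the kernel of $b$ at $|z|=1$ gives $\|\langle v\rangle^{-4}b[f]\|_{L^2_v}\le C\|\langle v\rangle^4f\|_{L^2_v}$. Let $\mathcal E$ denote the field integral in (4), and let $D$ be associated with $F_2$. Then

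$$X(\tau)\le C\Big(\|f(0)\|_{10}^2+\mathcal E+\tau X(\tau)+\int_0^\tau\!\!\int_\Omega\mathfrak a^2D\Big).\tag{29}$$

We estimate the last integral on an interval $(r/2,r)$ with $r\le\tau$. Put $\delta=r^{1+\kappa_2/2}$.

Where $d\ge\delta$, Proposition 4 gives $D\le C/\delta$. By (20), this region contributes at most

$$Cr^{\kappa_2/2}X(\tau)+Cr^{-2}\|f(0)\|_{10}^2.$$

Where $d<\delta$, Proposition 4 gives $D\le Cr^{-\kappa_1}d^{\kappa_1-1}$. Apply (19) on dyadic layers with $\epsilon=\kappa_1\kappa_2/8$. This region contributes at most

$$Cr^{-\kappa_1}\sum_{j\ge0}(2^{-j}\delta)^{\kappa_1-\epsilon}X(\tau)\le Cr^\kappa X(\tau),\qquad \kappa=\kappa_1\kappa_2/4.$$

Sum these bounds over $r=2^{-j}\tau\ge s$. On the remaining times, which lie in $(0,s)$, use $\mathfrak a\le C\langle x\rangle^{-2}$. With $\omega(s)=\int_0^s\int_\Omega\langle x\rangle^{-4}D$, we obtain

$$\int_0^\tau\!\!\int_\Omega\mathfrak a^2D\le C\big(\tau^\kappa X(\tau)+s^{-2}\|f(0)\|_{10}^2+\omega(s)\big).$$

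By (9), $\omega(0+)=0$. For $\tau\le\tau_*$ small, the terms containing $X(\tau)$ are absorbed in (29). This proves (4).

If the data and the fields agree, let $s\to0$ to get $f=0$ on the first interval. Repeat on consecutive intervals of length $\tau_*$. ∎

*Proof of Corollary 2.* (a) The solutions of [CM] have square-integrable velocity gradients on bounded sets and stay close to the Maxwellian in weighted $L^\infty$. The Maxwellian satisfies (3). By (6), so do its small perturbations.

(b) These solutions are classical for $t>0$, and they satisfy (3) by the lower bounds in [HST]. Identity (8) on $(t_1,T)$, with $t_1\to0$, gives the required integrability of $\nabla F$.

(c) The Poisson field is bounded by the $W^{2,p}$ estimate. For both systems and $t\le1$,

$$\|(E_1-E_2,B_1-B_2)(t)\|_{L^2}\le C\sup_{t'\le t}\|f(t')\|_8.$$

This follows from the elliptic estimate in the Poisson case, and from unitarity of the Maxwell group in the other. Insert it in (4), let $s\to0$, and absorb it for small $\tau$. Then iterate. ∎

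## 6. Large data: proof of Theorem 3

For $0\le F^*\le C\langle v\rangle^{-22}$, let $E^*$ be either zero or the Poisson field of $F^*$. Put

$$\mathcal Lw=Yw+E^*\cdot\nabla w-A[F^*]:\nabla^2w+c[F^*]w.$$

**Comparison.** Let $|w|\le C\langle v\rangle^{-22}$, with $\nabla w$ and $\mathcal Lw$ in $L^2$ on bounded sets. Suppose $\mathcal Lw\le0$, $w(0)\le0$, and $w\le\mathcal Rw$ on $\Gamma_-$. Then $w\le0$.

Indeed, (5) with $\Xi(w)=w_+^2$ gives (8) for $w_+$, as an inequality and with $H=0$. Since $w_+\le\mathcal Rw_+$, Lemma 7 and Gronwall's inequality apply.

**Barriers.** Let

$$\Psi=\langle v\rangle^{-22}+K_1M(1-\psi).$$

For $K_1$ large we have $\widetilde\Psi\le K_1$, and hence $\Psi\ge\mathcal R\Psi$ on $\Gamma_-$. By (7),

$$(A:\nabla^2-c)\langle v\rangle^{-22}=\big((2\gamma-38)\rho\langle v\rangle^\gamma+O(1)\big)\langle v\rangle^{-22}.$$

Thus $\mathcal L(e^{C_1t}\Psi)\ge0$ for some $C_1$.

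Next let $\Phi=\zeta(v)(1+K_2\psi)$, where $\zeta\in C_c^\infty(B_\delta)$ is radial, nonnegative, and positive on $\overline B_{\delta/2}$. For $K_2$ large we have $M\widetilde\Phi\ge\zeta$. Since $\alpha+\beta=1$, it follows that $\Phi\le\mathcal R\Phi$ on $\Gamma_-$. Multiply $\zeta$ by a small constant so that $\Phi\le F_0$. Clearly $\mathcal L\Phi\le C_2\Psi$ for some $C_2$.

By comparison, any solution of $\mathcal LF=0$ in the above class, with datum $F_0$ and boundary condition (2), satisfies

$$\big(\Phi-C_2te^{C_1t}\Psi\big)_+\le F\le Ke^{C_1t}\Psi.\tag{30}$$

The constants depend on $F^*$ only through its upper bound.

**The linear problem.** Let $2\delta'=\min_{|v|\le\delta/2}\zeta$, and define

$$\mathcal C=\{F^*\in L^2(\mathcal U):\ \delta'\mathbf 1_{|v|\le\delta/2}\le F^*\le2K\Psi\}.$$

Condition (3) holds uniformly on $\mathcal C$.

Fix $F^*\in\mathcal C$ and a cutoff $\chi_R(v)$ equal to $1$ on $B_R$. In $\mathcal L$, replace $A$ by $\chi_RA+(1-\chi_R)I$ and $c$ by $\chi_Rc$. After enlarging $C_1$ once, $e^{C_1t}\Psi$ remains a supersolution for every $R$.

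In divergence form, the new operator has bounded coefficients and a uniformly elliptic matrix. By [Z, Theorem 1.1], its in-flow problem has a unique bounded, rapidly decaying weak solution for bounded data with compact support. The unweighted energy estimate for positive parts gives the comparison principle for this problem.

Start from $F^{(0)}=0$. Let $F^{(j+1)}$ be the solution with datum $\chi_RF_0$ and in-flow $\chi_R\mathcal RF^{(j)}$. By induction,

$$0\le F^{(j)}\le F^{(j+1)}\le Ke^{C_1t}\Psi.$$

By (8), the velocity gradients are bounded in $L^2$ on each bounded set, uniformly in $j$ and in large $R$.

Let $j\to\infty$ and then $R\to\infty$, taking weak limits of the functions, gradients and traces in the linear form of (5). We obtain a solution $\mathcal TF^*$ of $\mathcal LF=0$ with datum $F_0$ and condition (2). It is unique by comparison.

**The fixed point.** By (30), $\mathcal T$ maps $\mathcal C$ into itself when $T$ is small. Its image is relatively compact in $L^2$, by the interior estimate (11) and the pointwise upper bound.

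If $F_j^*\to F^*$ in $\mathcal C$, then the coefficients $A$, $b$ and $E^*$ converge in $L^2$ on bounded sets. Every limit point of $\mathcal TF^*_j$ therefore solves the linear problem for $F^*$. Hence $\mathcal T$ is continuous. Schauder's theorem gives a nondegenerate solution $F\in\mathcal C$.

**Uniqueness.** Let $F'$ be another nonnegative solution with datum $F_0$, and let $[0,t_1]$ be the largest interval on which $F'=F$. Suppose $t_1<T$. Then $F'(t_1)\ge\delta'\mathbf 1_{|v|\le\delta/2}$.

The lower barrier required no ellipticity. So we may apply it from time $t_1$ with $F^*=F'$. It shows that $F'$ is nondegenerate for a short time after $t_1$. Theorem 1, or Corollary 2(c), then gives $F'=F$ beyond $t_1$, a contradiction. ∎
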